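\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restatemain}{Theorem \ref{thm:main}}
\newtheorem*{restatelower}{Theorem \ref{thm:lower}}

\newcommand{\etal}{\emph{et al.}}
\newcommand{\ball}{\mathsf{ball}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\osc}{\mathsf{osc}}
\newcommand{\depth}{\mathsf{depth}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}

\title{Polylogarithmic approximation for low-distortion embeddings\\ into arbitrary 1-dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider minimum-distortion embeddings of an unweighted $n$-vertex graph $G$ into a subdivision of a graph $H$ with $h$ edges. When distortion $c$ is possible, an algorithm of Carpenter, Fomin, Lokshtanov, Saurabh and Sidiropoulos achieves distortion $\cO(c^{24}h^9)$ in time $8^hn^{\cO(1)}$. Even for the real line, which is the case $H=K_2$, the best bound known in polynomial time was $\cO(c^2)$. We give
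\begin{itemize}
\item a deterministic algorithm that runs in time $8^hn^{\cO(1)}$ and achieves distortion $\cO(c\,h^2\log^{14}(2ch))$;
\item lower bounds showing that, under standard assumptions, a polylogarithmic ratio is unavoidable for every fixed $H$, and that the running time must be exponential in $h$.
\end{itemize}
In particular, the approximation ratio for embedding unweighted graphs into the line drops from $\cO(\sqrt n)$ to a polylogarithmic function of the optimum.
\end{abstract}

\section{Introduction}

A low-distortion embedding replaces a metric space by a simpler one while roughly preserving all distances. The simplest targets are 1-dimensional: the line, the circle, and more generally a graph $H$ whose edges may be given any lengths. For weighted inputs, the minimum distortion is hard to approximate within a polynomial factor already on the line \cite{BCIS}. Much of the algorithmic work therefore concerns shortest-path metrics of unweighted graphs.

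For these metrics too, the known algorithms lose a polynomial factor. If distortion $c$ is possible, B\u{a}doiu \etal~\cite{BDG} find an embedding into the line with distortion $\cO(c^2)$. Carpenter \etal~\cite{CFLSS} handle every graph $H$. In time $8^hn^{\cO(1)}$ they achieve distortion $64\cdot10^6\cdot c^{24}(h+1)^9$, where $h$ is the number of edges of $H$.\footnote{Their theorem statement calls $h$ the number of vertices, but the proof sets $h=|E(H)|$. We follow the proof.}

In this paper we show that a polylogarithmic loss is enough, and that it is necessary.

\subsection{Our contribution}

Our main result is proved in Sections~\ref{sec:load} and~\ref{sec:approx}.

\begin{restatemain}
Given a connected $n$-vertex graph $G$, a connected graph $H$ with $h\ge1$ edges and a positive integer $c$, a deterministic algorithm running in time $8^hn^{\cO(1)}$ either certifies that $G$ has no embedding of distortion at most $c$ into a subdivision of $H$, or finds such an embedding of distortion $\cO(c\,h^2\log^{14}(2ch))$.
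\end{restatemain}

Trying $c=1,2,\dots$ gives a polynomial-time $\cO(\log^{14}(2c_\OPT))$-approximation for every fixed $H$, where $c_\OPT$ is the optimal distortion. To our knowledge no ratio subpolynomial in $c_\OPT$ was known for the line, even when $G$ is a tree. At the price of a worse dependence of the running time on $H$, the ratio can be made independent of $H$ (Corollary~\ref{cor:noH}).

One would like a constant ratio, and a running time polynomial in $h$. Section~\ref{sec:lower} rules out both.

\begin{restatelower}
\textup{(a)} For every fixed $H$, it is NP-hard to approximate the minimum distortion within any constant, even when $G$ is a tree. A polynomial-time algorithm with ratio $o(\sqrt{\log n/\log\log n})$ would give quasi-polynomial time algorithms for all of NP.
\textup{(b)} Unless ETH fails, the task in Theorem~\ref{thm:main} cannot be solved in time $2^{o(h)}n^{\cO(1)}$, even if distortion $(ch)^{\cO(1)}$ is allowed.
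\end{restatelower}

Since $c_\OPT\le 2n$, the best ratio for a fixed $H$ is thus determined up to the exponent of the logarithm. We do not determine that exponent. We also do not know whether the factor $h^2$ can be removed in single-exponential time.

\subsection{Related work}

\paragraph{Embedding into 1-dimensional spaces.}
The $\cO(c^2)$ bound of \cite{BDG} gives an $\cO(\sqrt n)$-approximation for the line. The same paper obtains the ratio $\tilde\cO(n^{1/3})$ for unweighted trees and proves APX-hardness for unweighted graphs. Constant ratios are known for special graph classes \cite{DKL}. Chubarian and Sidiropoulos \cite{CS} extend polynomial distortion bounds to embeddings with outliers. Exact algorithms parameterized by the distortion are known for the line \cite{FFLLRS}, for cycles and generalized theta graphs \cite{GKM}, and for subdivisions of any fixed graph \cite{CFLSS}. Nayyeri and Raichel \cite{NR} approximate embeddings into a given graph of bounded treewidth, in time exponential in a power of the optimal distortion.

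\paragraph{Bandwidth and cutwidth.}
Feige \cite{Feige} gave a polylogarithmic approximation for bandwidth, later improved by Dunagan and Vempala \cite{DV}. Chudnovsky, Lokshtanov and Nevo \cite{CLN} recently gave a parameterized approximation. Cutwidth has a polylogarithmic approximation by recursive separators \cite{LR}. We need to approximate both objectives with a single layout (Theorem~\ref{thm:load}). Part (a) of Theorem~\ref{thm:lower} is a short reduction from the hardness of bandwidth, due to Dubey, Feige and Unger \cite{DFU}.

\paragraph{Techniques that we use.}
Our clusterings use the random shifts of Miller, Peng and Xu \cite{MPX}, in the form given by Elkin and Neiman \cite{EN}. Our linear program is a spreading relaxation in the tradition of \cite{LR,ENRS}. Summing random distance functions over all scales goes back to Feige \cite{Feige} and Rao \cite{Rao}, and we derandomize this step with a pessimistic estimator \cite{Raghavan}. The division of $G$ into line-like stretches and a few exceptional regions follows \cite{CFLSS}, and our list of target graphs is a variant of their quasi-subgraphs. Voronoi quotients of $G$ are used in \cite{CS}. Minors of the target are obtained from well-separated subgraphs of $G$ as in \cite{CDNRV}.

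\section{Notation and definitions}

The graphs $G$ and $H$ are simple and connected, each has at least one edge, and $V=V(G)$. Minors are multigraphs. Balls are closed, logarithms are to base two, and the constants in $\cO(\cdot)$ are absolute.

We regard a graph with positive edge lengths as a continuous space in which each edge is an interval. A \emph{host} is the graph $H$ with positive edge lengths. Embedding into a weighted subdivision of $H$ is the same as embedding into a host. The distortion of an embedding is the product of its expansion and its contraction. After rescaling the host $X$, an embedding $f:V\to X$ of distortion at most $c$ satisfies
\[
d_G(u,v)\le d_X(f(u),f(v))\le c\cdot d_G(u,v)\qquad\text{for all }u,v\in V.
\]
We call such a map a \emph{$c$-embedding}. It suffices to check the upper bound on the edges of $G$.

A \emph{layering} of a graph is an integer-valued function on its vertices that changes by at most one along each edge. Its \emph{levels} are the preimages of the integers. The \emph{cost} of a set $S\subseteq V$ is
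\[
\cost(S)=\min\bigl\{|V(J)|+c\cdot(\text{number of components of }J):\ J\text{ a subgraph of }G,\ S\subseteq V(J)\bigr\}.
\]
Whenever an algorithm returns a layering whose levels have bounded cost, it also returns subgraphs $J$ that witness the bound. Cost is monotone and subadditive, and $|S|\le\cost(S)$. Cutting an Euler tour of a spanning tree of each component of $J$ into pieces shows that, for integers $1\le r\le c$,
\begin{equation}\label{eq:cover}
S\text{ is covered by at most }2\,\cost(S)/r\text{ sets of diameter at most }r.
\end{equation}

\section{Overview of our results and techniques}

\paragraph{The line.}
Up to a constant factor, embedding into the line amounts to finding a layering in which every level lies on a short closed walk. It is not enough for the levels to be small, since their vertices must also be cheap to connect. We estimate the cost of a level by the total weight of the clusters that it meets, in a family of connected clusters of all scales. The image of a connected cluster under a layering is an interval. So we seek a layering in which no integer is covered by intervals of large total weight.

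This problem combines two objectives that pull in opposite directions. As in bandwidth, the clusters must be spread apart. As in cutwidth, most of them must not be stretched. We first decide how much to stretch each cluster. A linear program finds a long sequence of nested, balanced, cheap cuts, and recursion gives a map from the graph to a tree. The map spreads half of the clusters, and it also spreads the stretch that it creates itself. Logarithmically many such trees define a metric in which the total stretch in a ball grows linearly with the radius. A sum of bump functions turns this metric into a layering.

\paragraph{General $H$.}
We cut $G$ into \emph{cells} of size polynomial in $c$ and $h$, so that all logarithms become logarithms of $ch$. Each cell is laid out along a single edge. Either this edge is pendant, or it separates the exits of the cell into two groups. We show that an optimal embedding makes one of these choices available for every cell, in such a way that the resulting graph is a minor of a subdivision of $H$. Only $4^h$ combinations of choices need to be examined.

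\section{Preliminaries on embeddings into general graphs}

Given a $c$-embedding $f:V\to X$, fix for every edge $uv$ of $G$ a shortest path in $X$ from $f(u)$ to $f(v)$, called the \emph{image} of $uv$. For $S\subseteq V$, let $X[S]$ be the union of $f(S)$ and the images of the edges of $G[S]$. It is connected if $G[S]$ is. Every point of $X[S]$ is within distance $c/2$ of $f(S)$, so
\begin{equation}\label{eq:fat}
d_G(S,S')>c\quad\Longrightarrow\quad X[S]\cap X[S']=\emptyset.
\end{equation}

\begin{lemma}\label{lem:opt}
Let $f:V\to X$ be a $c$-embedding into a host, and let $x_0$ be a vertex of $H$. Then $g^*(v)=\lfloor d_X(x_0,f(v))/c\rfloor$ is a layering of $G$ whose levels have cost at most $6hc$.
\end{lemma}
\begin{proof}
Clearly $g^*$ is a layering. On each edge of $H$, the function $d_X(x_0,\cdot)$ has at most two linear pieces, of slopes $\pm1$. So a level is mapped into at most $2h$ intervals of length at most $c$. Since $f$ is non-contracting, the vertices mapped into one interval lie on a walk of length at most $c$. Their cost is at most $2c+1\le3c$.
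\end{proof}

For each edge $uv$ of $H$ choose one of six operations: keep it, contract it, or delete it and attach a new pendant edge to $u$, to $v$, to both, or to neither. Then remove isolated vertices. The \emph{catalogue} of $H$ consists of the connected multigraphs obtained in this way. It has at most $6^h$ members, each with at most $2h$ edges. In each member, the degrees that are at least three sum to at most $2h$.

\begin{lemma}\label{lem:catalogue}
Every connected minor of a subdivision of $H$ that has an edge is homeomorphic to a member of the catalogue. Conversely, let $Y$ be a graph with integer edge lengths, given with a homeomorphism to a member. A $c'$-embedding of $G$ into the integer points of $Y$ can be converted in polynomial time into a $(c'+1)$-embedding into a host, with all lengths and positions multiples of $1/(2h)$.
\end{lemma}
\begin{proof}
Follow the path that replaces $uv$ through the minor operations. If none of its edges is deleted, it remains a path or is contracted to a point. Otherwise the parts before the first and after the last deleted edge are contracted or become pendant paths. The parts between deleted edges are separate components. They vanish unless the minor is a path, and $K_2$ is in the catalogue.

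For the converse, view $Y$ as the member with suitable edge lengths, which we may take to be multiples of $1/(2h)$. Kept edges retain their lengths, and contracted edges get length $1/(2h)$. A deleted edge consists of its pendant edges and a middle piece of length $n$. Lift the embedding to this host. A path between two images either crosses a middle piece or projects to a walk in $Y$ that is no longer. So the lift is non-contracting. Distances grow by at most the total length of the contracted edges, which is less than one.
\end{proof}

We use the following clustering lemma in three different places.

\begin{lemma}[Clustering]\label{lem:cluster}
Let $(Z,\rho)$ be a finite pseudometric space, let $r>0$, and let $L\ge1$ be an integer. Let $U\subseteq Z$ have at most $2^L$ points, with nonnegative weights. In polynomial time one can find sets $P_p\subseteq\ball(p,15Lr)$, $p\in U$, that are pairwise at distance more than $r$ and cover at least half of the weight of $U$. If $\rho$ is the metric of an unweighted graph, each nonempty $P_p$ induces a connected subgraph.
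\end{lemma}
\begin{proof}
Choose independent integers $j_p\ge0$ with $\Pr[j_p\ge j]=(3/4)^j$. Put $y_p(v)=r\min(j_p,15L)-\rho(p,v)$ and
\[
P_p=\{v\in Z:\ y_p(v)\ge0\text{ and }y_p(v)>y_{p'}(v)+r\text{ for all }p'\in U\setminus\{p\}\}.
\]
The radius bound is immediate. The sets are separated because $y_p-y_{p'}$ is $2$-Lipschitz. In a graph, a step towards $p$ raises $y_p$ by one and every other $y_{p'}$ by at most one, which gives connectivity.

Fix $v\in U$, and ignore the truncation at $15L$ for the moment. Let $p$ maximize $y_p(v)$, with ties broken in a fixed order. Then $y_p(v)\ge y_v(v)\ge0$. Given the other variables, the event that $p$ is the maximizer has the form $j_p\ge j$ for some $j\ge0$. Conditioned on it, $j_p\ge j+2$ with probability $9/16$, and in that case $v\in P_p$. The truncation has an effect with probability at most $2^L(3/4)^{15L}\le1/16$. So $v$ is covered with probability at least $1/2$.

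The probability that $v\in P_p$, conditioned on any of the variables, is a sum over the truncated values of $j_p$ of products over $p'$. It can be computed exactly, so the method of conditional expectations applies.
\end{proof}

Apply the lemma $L+1$ times, each time with unit weights on the points of $U$ that are still uncovered, and keep the sets that cover a new point. We call the result an \emph{$r$-cover} of $U$. It consists of at most $|U|$ \emph{clusters} in $L+1$ \emph{colors}. Each cluster meets $U$ and lies within distance $15Lr$ of its \emph{center} $p\in U$. Clusters of the same color are at distance more than $r$.

\section{An approximation algorithm for layerings of small load}\label{sec:load}

In this section we are given a graph with vertex set $U$, and a family $\cC$ of nonempty subsets of $U$ called \emph{items}. An item $C$ has a positive integer weight $w_C$ and a fixed representative $v_C\in C$. We write $w(\cA)$ for the total weight of a subfamily $\cA$, and $\osc_C\,g=\max_Cg-\min_Cg$. The \emph{load} of a layering $g$ is
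\[
\max_{t\in\mathbb Z}\ w\bigl(\{C\in\cC:\ \textstyle\min_Cg\le t\le\max_Cg\}\bigr).
\]
If the items are the singletons, minimizing the load is the bandwidth problem, up to a constant factor. Items of size two add a cutwidth constraint for a second graph.

A set \emph{splits} an item if it contains some but not all of its points. A \emph{barrier of depth $s$} is a layering $\psi:U\to\{0,\dots,s\}$. Its \emph{width} is the maximum over $t$ of the weight of the items split by $\{\psi\ge t\}$. It \emph{separates} $A$ from $B$ if $\psi=0$ on $A$ and $\psi=s$ on $B$.

\begin{theorem}\label{thm:load}
Let $A,B\subseteq U$, and let $L,W,m$ be positive integers with $|U|,m\le2^L$ and $w(\cC)\le mW$. A deterministic algorithm, polynomial in the input size, $L$ and $m$, either fails or returns a layering $g$ of load $\cO(WL^{10})$ with $g\le0$ on $A$ and $g\ge\lceil m/8\rceil$ on $B$. It does not fail if there exist both a layering of load at most $W$, and a barrier of depth $m$ and width at most $W$ that separates $A$ from $B$.
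\end{theorem}

For $A=B=\emptyset$ the zero function is such a barrier. The algorithm fails only when one of the linear programs below is infeasible.

\subsection{The SPLIT algorithm}

\begin{lemma}\label{lem:round}
Let $s$ be a positive integer, and let $\psi:U\to[0,s]$ change by at most one along each edge. Suppose that $\psi=0$ on $A'$, that $\psi=s$ on $B'$, and that $\sum_Cw_C\,\osc_C\,\psi\le M$. Then one can find a barrier of depth $\lceil s/2\rceil$ and width at most $2M/s$ that separates $A'$ from $B'$.
\end{lemma}
\begin{proof}
For uniform $\theta\in[0,1)$, the layering $\psi'=\lfloor\psi+\theta\rfloor$ has $\mathbb E\,\osc_C\,\psi'=\osc_C\,\psi$. There are at most $|U|+1$ outcomes. Choose one with $\sum_Cw_C\,\osc_C\,\psi'\le M$. This sum is the total weight split by the $s$ sets $\{\psi'\ge t\}$, $1\le t\le s$, counted with multiplicity. So at least $\lceil s/2\rceil$ of these sets split weight at most $2M/s$ each. Select $\lceil s/2\rceil$ of them, and map each vertex to the number of selected sets that contain it.
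\end{proof}

\begin{lemma}[SPLIT]\label{lem:split}
Let $\gamma=6000$, and let $\cA\subseteq\cC$ have weight $M\ge\gamma WL$. If a layering of load at most $W$ exists, one can find a barrier of depth at least $M/(\gamma WL)$ and width at most $\gamma WL$ with the following property. The items of $\cA$ represented in its lowest level have weight at least $M/8$, and so do those represented in its highest level.
\end{lemma}
\begin{proof}
Let $R=M/(48W)$. By linear programming, find a pseudometric $\rho\le R$ on $U$, with $\rho\le1$ on edges, such that
\begin{equation}\label{eq:lp}
\sum_{C\in\cC}w_C\,\diam_\rho(C)\le M,\qquad
\sum_{C\in\cA}w_C\bigl(R-\rho(u,v_C)\bigr)\le\frac{RM}{16}\quad\text{for all }u\in U.
\end{equation}

To see that one exists, let $g^*$ have load at most $W$. Let $a_t\le W$ be the weight of the items of $\cA$ represented in level $t$, and put $F(u)=W^{-1}\sum_{t\le g^*(u)}a_t$. Then $F$ changes by at most one along edges, and
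\[
\sum_{C\in\cC}w_C\,\osc_CF=\sum_t\frac{a_t}{W}\cdot w\bigl(\{C:\textstyle\min_Cg^*<t\le\max_Cg^*\}\bigr)\le M.
\]
The items of $\cA$ with $F(v_C)$ in a given interval of length $2R$ have weight at most $(2R+1)W\le M/16$. So $\rho(u,v)=\min(R,|F(u)-F(v)|)$ is feasible.

Now take any solution $\rho$, and place the weight of each item of $\cA$ on its representative. By \eqref{eq:lp}, a ball of radius $R/2$ has weight at most $M/8$. Apply Lemma~\ref{lem:cluster} with $r=s:=\lfloor R/(30L)\rfloor\ge M/(2880WL)$. The resulting sets have weight at most $M/8$ each and at least $M/2$ in total. We can therefore group them into two unions $A'$ and $B'$, each of weight at least $M/8$, with $\rho(A',B')>s$. Apply Lemma~\ref{lem:round} to $\min(s,\rho(\cdot,A'))$.
\end{proof}

\subsection{The TREE algorithm}

\begin{lemma}[TREE]\label{lem:tree}
Let $\cA\subseteq\cC$. If a layering of load at most $W$ exists, one can find an unweighted tree $T$ of diameter at most $m$, a map $\pi:U\to V(T)$, and a family of \emph{served} items in $\cA$, such that:
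\begin{enumerate}
\item The served items have at least half of the weight of $\cA$, and all of it if $w(\cA)\le W$.
\item For each edge $uv$ we have $d_T(\pi(u),\pi(v))\le2$.
\item For each edge $e$ of $T$, the items $C\in\cC$ for which $\pi(C)$ meets both sides of $e$ have weight $\cO(WL^2)$.
\item A ball of integer radius $r\ge1$ in $T$ has $\cO(Lr)$ edges. The served items with $\pi(v_C)$ in the ball have weight $\cO(WL^2r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The recursion.} Let $M_0=384\gamma WL^2$. We build a binary recursion tree in which a node $x$ has a family $\cA_x$ of weight $M_x$. The root has the family $\cA$. If $M_x<M_0$, then $x$ is a leaf and its items are served.

Otherwise let $R_x=\lfloor M_x/M_0\rfloor$, and let $\psi_x$ be the barrier that SPLIT returns for $\cA_x$. Its depth is at least $384LR_x$, so its range contains $12L$ disjoint open intervals of length $32R_x$ with integer endpoints. Choose one that contains $\psi_x(v_C)$ for items of $\cA_x$ of weight at most $M_x/(12L)$, and let $t_x$ be its midpoint. The children $x^+$ and $x^-$ get the families
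\[
\cA_{x^\pm}=\{C\in\cA_x:\ \pm(\psi_x(v_C)-t_x)\ge16R_x\}.
\]
Each has weight between $M_x/8$ and $7M_x/8$. Since $w(\cA)\le2^LW$ and $(7/8)^6<1/2$, the internal nodes occupy at most $6L$ generations. Each generation discards weight at most $w(\cA)/(12L)$. This proves (1).

Obtain $T$ by joining every internal node $x$ to each of its children by a path of length $R_x$. The distance from $x$ to any descendant is at most $8M_x/M_0\le16R_x$. In particular the diameter of $T$ is at most $16w(\cA)/M_0\le m$.

\emph{The map.} Let $\depth$ denote the distance from the root in $T$. For a child $z=x^\pm$ define the layering
\[
\eta_z(u)=\depth(x)\pm(\psi_x(u)-t_x).
\]
Let $e$ be an edge of $T$ on the path that joins a recursion node $y$ to its parent, and let $i$ be the depth of its lower end. Define $U_e$ to be the set of all $u$ such that $\eta_z(u)\ge i$ for every recursion node $z$ that is $y$ or an ancestor of $y$, other than the root.

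If $e'$ lies above $e$, then $U_e\subseteq U_{e'}$. The two edges directly below a recursion node have disjoint sets. Hence the edges $e$ with $u\in U_e$ form a path starting at the root. Let $\pi(u)$ be its other end. Then $U_e$ is the preimage of the subtree below $e$.

If $uv$ is an edge, $u\in U_e$, and $e'$ is directly above $e$, then $v\in U_{e'}$. So $\pi(u)$ is within distance one of the lowest common ancestor of $\pi(u)$ and $\pi(v)$. The same holds for $\pi(v)$, which proves (2).

The set $U_e$ is the intersection of at most $6L$ sets, each of which splits weight at most $\gamma WL$. An item split by the intersection is split by one of these sets. This proves (3).

Let $C$ be served at a leaf $y$. For each $z=x^\pm$ on the way to $y$ we have $\eta_z(v_C)\ge\depth(x)+16R_x\ge\depth(y)$. Therefore $\pi(v_C)=y$.

\emph{Growth.} Call a recursion node $x$ \emph{big} if $M_x\ge3rM_0$, and \emph{small} otherwise. The paths from a big node to its children have length at least $3r$, so a ball of radius $r$ contains none of them in full. Such a ball therefore meets at most three of these paths, and at most one maximal subtree rooted at a small node. A subtree of this kind has at most $6L\cdot2\cdot3r$ edges, and its served items have weight less than $3rM_0$. Every leaf is small, so (4) follows.
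\end{proof}

\subsection{SPREADing the items}

\begin{proof}[Proof of Theorem~\ref{thm:load}]
\emph{A metric with linear growth.} By linear programming, find a function that satisfies the hypotheses of Lemma~\ref{lem:round} for $A$, $B$, $s=m$ and $M=mW$. The barrier in the statement is such a function. Lemma~\ref{lem:round} gives a barrier $\psi$ of depth $\lceil m/2\rceil$ and width at most $2W$ that separates $A$ from $B$. View $\psi$ as a map $\pi_0$ to a path $T_0$. It has properties (2)--(4) of Lemma~\ref{lem:tree}, with no served items.

Run TREE repeatedly on the items not yet served. At most $L+1$ maps $\pi_j:U\to V(T_j)$, $j\ge1$, serve all items. Define
\[
\rho(u,v)=\max_{j\ge0}d_{T_j}(\pi_j(u),\pi_j(v)),\qquad \ell_C=1+\diam_\rho(C).
\]
The pseudometric $\rho$ is integer-valued, at most $2$ on edges, and at most $m$ everywhere. We claim that for some $\Lambda=\cO(WL^4)$,
\begin{equation}\label{eq:growth}
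\sum_{C:\ \rho(u,v_C)\le r}w_C\min(\ell_C,r)\le\Lambda r\qquad\text{for all }u\in U\text{ and all integers }r\ge1.
\end{equation}
We have $\min(\ell_C,r)\le1+\sum_j\min(r,\diam\,\pi_j(C))$. Every item is served in some tree, so by (4) the terms $1$ contribute $\cO(WL^3r)$. Now fix $j$. Some point of $\pi_j(C)$ is at distance at least $\frac12\diam\,\pi_j(C)$ from $\pi_j(v_C)$. So the ball of radius $2r$ around $\pi_j(u)$ contains at least $\frac12\min(r,\diam\,\pi_j(C))$ edges that have points of $\pi_j(C)$ on both sides. By (3) and (4), the terms for $j$ contribute $\cO(Lr\cdot WL^2)$. Summing over $j$ proves \eqref{eq:growth}.

\emph{Bumps.} Let $r_{\max}$ be the least power of two greater than $m$. For each \emph{scale} $r=2,4,\dots,r_{\max}$, take a $2r$-cover of $(U,\rho)$. A cluster $P$ of scale $r$ has a \emph{bump} $\phi_P=\max(0,r-\rho(\cdot,P))$ and a \emph{coefficient} $\xi_P\in\{1,\dots,r\}$. There are at most $D=(L+1)^2$ pairs of a scale and a color. Bumps with the same pair have disjoint supports. Hence
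\[
F_0=\sum_P\min(\xi_P,\phi_P)
\]
is $D$-Lipschitz with respect to $\rho$, and $0\le F_0\le2(L+1)r_{\max}\le2Dm$. Put
\[
F=F_0+6D\psi,\qquad g=\Bigl\lceil\frac{F-2Dm}{8D}\Bigr\rceil.
\]
The function $F$ changes by at most $8D$ along an edge, so $g$ is a layering. Its values lie in $[-m,m]$. Moreover $g\le0$ on $A$, $g\ge\lceil m/8\rceil$ on $B$, and $|g(u)-g(v)|\le\rho(u,v)$ for all $u,v$. All of this holds for every choice of coefficients.

\emph{Choosing the coefficients.} An item $C$ contributes to the load at $t$ only if $|g(v_C)-t|<\ell_C$. We fix the coefficients one at a time, in order of non-increasing scale. Let $p_{C,t}$ be the probability that $|g(v_C)-t|<\ell_C$ when the coefficients not yet fixed are independent and uniform.

This event confines $F(v_C)$ to at most $16D\ell_C$ integers. If $v_C\in P$, then the term of $P$ in $F(v_C)$ equals $\xi_P$. Just after a coefficient of scale $r$ has been fixed, all coefficients of scale $r/2$ are still free, and one of their clusters contains $v_C$. At that moment, therefore,
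\begin{equation}\label{eq:prob}
p_{C,t}\le32D\min(\ell_C,r)/r.
\end{equation}
For $r=2$ this bound is trivial. It also holds with $r=r_{\max}$ before any coefficient is fixed.

Let $n_C\le D$ be the number of bumps that are positive at $v_C$ and whose coefficients are still free. Define
\[
Z_t=\sum_Cw_C(1+1/D)^{n_C}p_{C,t},\qquad\Theta=3000DL\Lambda,\qquad\Phi=\sum_{t=-m}^m\exp\Bigl(\frac{Z_t}{D\Theta}\Bigr).
\]
Since $(1+1/D)^D\le3$, inequalities \eqref{eq:growth} and \eqref{eq:prob} give $Z_t\le\Theta$ initially.

Suppose that we fix the next coefficient $\xi_P$, of scale $r$, uniformly at random. The only terms of $Z_t$ that change are those with $\phi_P(v_C)>0$. Let $Y$ be their sum after the step. Their sum before the step was $(1+1/D)\mathbb EY$. The support of $\phi_P$ lies in a ball of radius $31Lr$, so \eqref{eq:growth} and \eqref{eq:prob} give
\[
0\le Y\le3\cdot\frac{32D}{r}\cdot31Lr\Lambda\le\Theta.
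\]
For $0\le x\le1/D$ we have $\exp(x)\le1+(1+1/D)x$. Consequently
\[
\mathbb E\exp\Bigl(\frac{Y}{D\Theta}\Bigr)\le\exp\Bigl(\frac{(1+1/D)\mathbb EY}{D\Theta}\Bigr).
\]
Thus some value of $\xi_P$ does not increase $\Phi$.

We can find a good value in polynomial time. Each $p_{C,t}$ is computed exactly by convolving at most $D$ distributions on $\{1,\dots,2m\}$. If there are $N$ coefficients, it suffices to minimize $\Phi$ within a factor $1+1/N$ in each step. At the end $\Phi=\cO(m)$, and the load at $t$ is at most
\[
Z_t\le D\Theta\ln\Phi=\cO(D^2L^2\Lambda)=\cO(WL^{10}).\qedhere
\]
\end{proof}

\section{An approximation algorithm for embedding into arbitrary graphs}\label{sec:approx}

\subsection{The LAYER algorithm}

We first translate Theorem~\ref{thm:load} from load to cost.

\begin{lemma}[LAYER]\label{lem:layer}
There is an absolute integer constant $\beta\ge1$ with the following property. Let $A,B\subseteq U\subseteq V$, and let $k,L,m$ be positive integers with $|U|,c,m\le2^L$ and $\cost(U)\le mk$. An algorithm, polynomial in the input size, $L$ and $m$, either fails or returns a layering $g$ of $G[U]$ whose levels have cost at most $\beta kL^{13}$, with $g\le0$ on $A$ and $g\ge\lceil m/8\rceil$ on $B$. It does not fail if both of the following hold.
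\begin{enumerate}
\item[(a)] $G$ has a layering whose levels have cost at most $k$.
\item[(b)] For $U^+=\ball_G(U,15cL)$, the graph $G[U^+]$ has a layering $\psi^*:U^+\to\{0,\dots,m\}$ with $\psi^*=0$ on $A$ and $\psi^*=m$ on $B$ such that, for each $t$, the ends of the edges between levels $t-1$ and $t$ form a set of cost at most $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each power of two $r$ with $1\le r\le c$, take an $r$-cover of $U$ in $(V,d_G)$, and give its clusters weight $rL$. Add the singletons of $U$ as a lowest scale of clusters, each of weight $L$. All clusters are connected in $G$ and contained in $U^+$. For $S\subseteq V$, let $\mu(S)$ be the total weight of the clusters that meet $S$.

By \eqref{eq:cover}, a set $S$ meets at most $2\,\cost(S)/r$ clusters of scale $r$ in each color. Hence
\begin{equation}\label{eq:mu}
\mu(S)\le\bigl(2L(L+1)^2+L\bigr)\cost(S)\le9L^3\cost(S).
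\end{equation}

Conversely, let $S\subseteq U$. For each cluster below the top scale that meets $S$, pick a vertex of $S$ in it and a cluster of the next scale that contains this vertex. Join the two centers by a shortest path. Its length is at most $45$ times the weight of the first cluster. Together with the centers of the top-scale clusters that meet $S$, these paths form a subgraph containing $S$. Every component contains one of those centers, and a top-scale cluster has weight at least $(1+c)/3$. So $\cost(S)\le45\mu(S)$, with an explicit witness.

Apply Theorem~\ref{thm:load} to $G[U]$ with $W=9L^3k$ and one item $P\cap U$ for each cluster $P$. By \eqref{eq:mu}, the total weight is at most $mW$. If the layering in (a) takes values at most $t$ and at least $t$ on $P$, then $P$ meets level $t$, because $P$ is connected. So the restriction of this layering to $U$ has load at most $W$. Likewise, a cluster split by $\{\psi^*\ge t\}$ contains an edge between levels $t-1$ and $t$. So the restriction of $\psi^*$ is a barrier of width at most $W$. Finally, each level $S$ of the output has $\mu(S)=\cO(WL^{10})$, and hence cost $\cO(kL^{13})$.
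\end{proof}

\subsection{Cutting the graph into cells}

Choose a maximal set of vertices at pairwise distance more than $4c$, and call them \emph{nodes}. Assign each vertex to its nearest node, with ties broken in a fixed order. The \emph{part} $V_z$ of a node $z$ is connected, and
\[
\ball_G(z,2c)\subseteq V_z\subseteq\ball_G(z,4c).
\]
Let $\Gamma$ be the connected graph on the nodes in which $z\ne z'$ are adjacent when $d_G(V_z,V_{z'})\le c$. We identify a set of nodes with the union of their parts, and $|\cdot|$ always counts vertices of $G$.

The nodes of degree at least three are \emph{special}. If there is none, we declare one arbitrary node special. The components of $\Gamma$ that remain after deleting the special nodes are paths, called \emph{threads}.

\begin{lemma}\label{lem:threads}
If $G$ has a $c$-embedding into a host, then there are at most $2h$ special nodes and at most $4h$ threads, and every part has at most $54hc^2$ vertices.
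\end{lemma}
\begin{proof}
Let $f$ be the embedding and let $zz'\in E(\Gamma)$. Walk from $z$ inside $V_z$, then along a path of length at most $c$ to $V_{z'}$, and then inside $V_{z'}$ to $z'$. Suppose that the image of an edge of this walk contains $f(z'')$ for a node $z''$. Then $\ball_G(z'',2c)$ meets $V_z\cup V_{z'}$, so $z''\in\{z,z'\}$. Thus $f(z)$ and $f(z')$ are joined by a path that avoids the images of all other nodes.

Order the nodes mapped to each closed edge of $H$ along that edge. A node that is neither first nor last can be adjacent only to its predecessor and its successor. So every node of degree at least three is first or last on some edge, and there are at most $2h$ such nodes. Each of their neighbors is among the first two or the last two nodes on some edge. Every thread contains such a neighbor, so there are at most $4h$ threads. If no node has degree at least three, there are at most two threads.

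Finally, a part meets at most $8c+1$ levels of the layering in Lemma~\ref{lem:opt}.
\end{proof}

If a conclusion of the lemma is false, the algorithm \emph{rejects}, that is, it reports that no $c$-embedding exists. We use the parameters
\begin{itemize}
\item $L=\lceil\lambda\log(2ch)\rceil$, for a sufficiently large absolute constant $\lambda$;
\item $k=120hc$ and $k'=\beta kL^{13}$ (the input and output costs of LAYER);
\item $q=4k'/c+1=\cO(hL^{13})$.
\end{itemize}
Every set that we handle below consists of $\cO(hqL)$ nodes, and so has $\cO(h^3c^2L^{14})$ vertices. We choose $\lambda$ so that this is at most $2^L$.

\paragraph{Gates and cores.}
A \emph{block} is a sequence of $3q$ consecutive nodes of a thread, and a \emph{stretch} is a sequence of $2L+1$ consecutive blocks. Divide every thread that has room for at least two stretches into consecutive stretches and a remainder shorter than a stretch.

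In each stretch we choose a block, called a \emph{gate}, that is neither first nor last and has at most twice as many vertices as each of its two neighboring blocks. To find it, start at the middle block, and move to a neighbor with fewer than half as many vertices for as long as possible. There are fewer than $L$ moves. A gate consists of a \emph{middle} of $q$ nodes between two \emph{flanks} of $q$ nodes.

The components of $\Gamma$ that remain after deleting the gates are the \emph{cores}. Each gate joins two distinct cores, since a thread with a gate has at least two. A core $K$ has $\cO(hqL)$ nodes and is adjacent to $d_K\le8h$ gates. Let $K^+$ be the core together with the adjacent flanks, and let $K^{++}$ be the core together with the adjacent gates. Each of these gates has its own neighboring block inside $K$, so
\begin{equation}\label{eq:mass}
|K^{++}|\le3|K|.
\end{equation}
A path of length at most $c$ between two parts meets only these parts and the parts of their common neighbors in $\Gamma$. It follows that $K^+$ and every subpath of a gate induce connected subgraphs of $G$.

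Until Section~\ref{sec:final} we assume that there is at least one gate.

\paragraph{Cutting a gate.}
Let the gate $j$ join the cores $K$ and $K'$. Run LAYER with $U=K^{++}\cup K'^{++}$, $A=B=\emptyset$ and $m=|U|$. If it fails we reject, which is correct by Lemma~\ref{lem:opt}. Let $g_j$ be the output.

A set of diameter at most $c$ meets at most two parts of the gate. By \eqref{eq:cover}, each level of $g_j$ therefore meets fewer than $q$ parts of the middle. The sets $g_j(V_z)$, for $z$ in the middle, are $q$ intervals of integers with no common point. So two of them are disjoint. After negating $g_j$ if necessary, we obtain nodes $z,z'$ of the middle, with $z$ nearer to $K$, such that
\[
t_j:=\max g_j(V_z)<\min g_j(V_{z'}).
\]
Give to $K$ all parts of the gate up to and including $V_z$, and the vertices with $g_j\le t_j$ in the parts strictly between $z$ and $z'$. Give the rest of the gate to $K'$. The edges between these two sets are the \emph{cut edges} of $j$. Each of them joins level $t_j$ to level $t_j+1$. Hence the nonnegative layering
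\[
\phi_j=\bigl|g_j-t_j-\tfrac12\bigr|-\tfrac12
\]
vanishes at both ends of every cut edge of $j$. Its levels have cost at most $2k'$.

The \emph{cell} $Q_K$ consists of $K$ and everything given to it, so $K^+\subseteq Q_K\subseteq K^{++}$. The cells partition $V$, and every edge between two cells is a cut edge.

\subsection{The CELL algorithm}

Let $K$ be a core and let $\cR$ be a subset of its gates. A \emph{layout} for $(K,\cR)$ is a layering $\chi:Q_K\to\{0,\dots,s\}$ of $G[Q_K]$, for some $s\le n$, such that
\begin{itemize}
\item every level has cost $\cO(hk')$;
\item $\chi=s$ on the vertices incident with cut edges of gates in $\cR$, and $\chi=0$ on those incident with cut edges of the other gates.
\end{itemize}
Let $\phi_0=\min_j\phi_j$ on $Q_K$, where $j$ ranges over the gates of $K$. Its levels have cost at most $b:=16hk'$. So $\phi_0$ is a layout for $\cR=\emptyset$, and CELL returns it in this case.

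For $\cR\ne\emptyset$, CELL calls LAYER with the following input. Number the nodes of each adjacent flank starting from $K$. Let $U$ consist of $K$ and the first two nodes of each of these flanks. Let $B$ consist of the second nodes for the gates in $\cR$, and $A$ of the second nodes for the other gates. Let $m=\lceil|K|/(20hc)\rceil$. Every part is connected and has at least $c$ vertices, so $\cost(U)\le2|U|\le6|K|\le mk$, as required. CELL fails if this call fails.

\begin{lemma}\label{lem:cell}
If the call succeeds, a layout for $(K,\cR)$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Let $g$ be the output and let $s=\lceil m/8\rceil$. Define $\psi=\min(s,\max(0,g))$ on $U$. On the rest of $Q_K$, let $\psi=s$ in the gates of $\cR$ and $\psi=0$ in the other gates. This is a layering of $G[Q_K]$.

Next we compress $\phi_0$ by setting
\[
\phi(v)=\bigl\lfloor\,|\{u\in Q_K:\phi_0(u)<\phi_0(v)\}|\,/\,b\,\bigr\rfloor.
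\]
The levels of $\phi_0$ have at most $b$ vertices, so $\phi$ is a layering. It vanishes where $\phi_0$ does. By \eqref{eq:mass} we have $|Q_K|\le480hcs$, so $\phi\le s/2$.

A nonempty level $S$ of $\phi$ is a union of consecutive levels of $\phi_0$, and $|S|\le2b$. Every component of $G[S]$ has a vertex with a neighbor outside $S$. This vertex lies in the lowest or the highest level of $\phi_0$ within $S$; if the neighbor is outside $Q_K$, it lies in level zero. Adding $G[S]$ to the witnesses for these two levels creates no new component. Hence $\cost(S)\le4b$.

Let $\chi$ be the pointwise median of $\phi$, $\psi$ and $s-\phi$. It is a layering. At the ends of cut edges $\phi=0$, so there $\chi=\psi$ has the required value. If $\chi(v)=t$, then either $\phi(v)\in\{t,s-t\}$, or $0<\psi(v)=t<s$. In the second case $v\in U$ and $g(v)=t$. So each level of $\chi$ has cost at most $8b+k'$.
\end{proof}

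\subsection{Finding the target graph}

A choice of a set $\cR_K$ for every core defines a connected multigraph $H^*$. It has an edge $a_Kb_K$ for every core and an edge for every gate. At the core $K$, the edge of a gate ends in $b_K$ if the gate is in $\cR_K$, and in $a_K$ otherwise.

\begin{lemma}\label{lem:minor}
If $G$ has a $c$-embedding into a host, then there are proper subsets $\cR_K$ of the gates of each core such that CELL succeeds on every $(K,\cR_K)$ and $H^*$ is a minor of a subdivision of $H$.
\end{lemma}
\begin{proof}
Let $f:V\to X$ be the embedding. For a gate $j$ of $K$, let $T_{K,j}$ be its flank next to $K$ without the first node. Put $X_K=X[K^+]$ and $X_{K,j}=X[T_{K,j}]\subseteq X_K$. These sets are connected. By \eqref{eq:fat}, the sets $X_K$ are pairwise disjoint, the sets $X_{K,j}$ are pairwise disjoint, and $f(K)$ avoids every $X_{K,j}$.

\emph{The gates.} Let $j$ join $K$ and $K'$. Let $N_j$ be the middle of $j$ together with its two neighboring nodes. The set
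\[
X[T_{K,j}\cup N_j\cup T_{K',j}]=X_{K,j}\cup X[N_j]\cup X_{K',j}
\]
is connected. Take a minimal path $\Pi_j$ in it from $X_{K,j}$ to $X_{K',j}$. The interior of $\Pi_j$ lies in $X[N_j]$. Every edge of $G[K^+]$ either lies in $G[T_{K,j}]$ or is at distance more than $c$ from $N_j$, and likewise for $K'$. So, by \eqref{eq:fat}, the interior of $\Pi_j$ avoids the sets $X_{K''}$ of all cores $K''$, and all other paths $\Pi_{j'}$.

\emph{The cores.} A connected subset of $X$ meets an edge of $H$ in at most two intervals. Each of them contains an end of the edge, unless the subset lies inside that edge. Hence $X_K\setminus\bigcup_jX_{K,j}$ is a union of at most $2h+d_K\le10h$ intervals, each within an edge of $H$. The points of $f(K)$ lie in these intervals and are pairwise at distance at least one. Also $|K|\ge3q\ge20h$. So $X_K\setminus\bigcup_jX_{K,j}$ contains an open interval $\sigma$, interior to an edge of $H$, of length at least
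\[
\frac{|K|}{10h}-1\ge\frac{|K|}{20h}>(m-1)c,
\]
where $m$ is the value used by CELL.

If $X_K\setminus\sigma$ is connected, contract it to $a_K$, keep half of $\sigma$ as a pendant edge, and set $\cR_K=\emptyset$. Otherwise $X_K\setminus\sigma$ has two components, and each $X_{K,j}$ lies in one of them. Contract a component that contains some $X_{K,j}$ to $a_K$, and the other one to $b_K$. Let $\cR_K$ consist of the gates whose sets lie in the latter. Together with the paths $\Pi_j$, this exhibits $H^*$ as a minor of a subdivision of $H$.

\emph{CELL succeeds.} Suppose that $\cR_K\ne\emptyset$, so that $\sigma$ is a bridge of $X_K$. Since $k\ge6hc$, condition (a) of Lemma~\ref{lem:layer} holds by Lemma~\ref{lem:opt}. For (b), note that $U^+\subseteq K^+$ because $q\ge15L+2$. Choose $m$ points of $\sigma\setminus f(V)$ that are more than $c$ apart along $\sigma$. For $v\in K^+$, let $\psi^*(v)$ be the number of these points that separate $f(v)$ in $X_K$ from the component contracted to $a_K$.

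Then $\psi^*=0$ on $A$ and $\psi^*=m$ on $B$. The image of an edge of $G[K^+]$ contains at most one chosen point, so $\psi^*$ is a layering. The ends of the edges between levels $t-1$ and $t$ are mapped within distance $c$ of the $t$-th point. They therefore lie in three levels of the layering in Lemma~\ref{lem:opt}, and have cost at most $18hc\le k$.
\end{proof}

\subsection{The approximation algorithm}\label{sec:final}

\begin{theorem}\label{thm:main}
Given a connected $n$-vertex graph $G$, a connected graph $H$ with $h\ge1$ edges and a positive integer $c$, a deterministic algorithm running in time $8^hn^{\cO(1)}$ either certifies that $G$ has no embedding of distortion at most $c$ into a subdivision of $H$, or finds such an embedding of distortion $\cO(c\,h^2\log^{14}(2ch))$.
\end{theorem}
\begin{proof}
A depth-first traversal embeds $G$ into an edge with distortion less than $2n$, so assume that $c<2n$. Construct the gates and cells as above. If there is no gate, then $V$ is a single core. In that case run LAYER with $U=V$, $A=B=\emptyset$ and $m=n$, and reject if it fails. Otherwise use its output, shifted to start at zero, as the layout, and continue with the embedding step for $H^*=K_2$.

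\emph{The search.} Contracting all edges $a_Kb_K$ in Lemma~\ref{lem:minor} shows that, if a $c$-embedding exists, the multigraph of cores and gates is a minor of a subdivision of $H$. By Lemma~\ref{lem:catalogue}, the values $d_K\ge3$ then sum to at most $2h$. We reject if they do not.

If $d_K=1$, set $\cR_K=\emptyset$. If $d_K=2$, let $\cR_K$ be a singleton on which CELL succeeds, or $\emptyset$ if there is none. This choice is safe. Replacing $\emptyset$ by a singleton deletes a pendant edge of $H^*$ and subdivides an edge, so $H^*$ remains a minor of a subdivision of $H$. For the cores with $d_K\ge3$, try all combinations of subsets on which CELL succeeds. There are at most $4^h$ combinations.

We look for a combination whose graph $H^*$ is homeomorphic to a member of the catalogue. If there is none we reject, which is correct by Lemmas~\ref{lem:minor} and~\ref{lem:catalogue}. To test for homeomorphism, suppress the vertices of degree two, leaving a single loop in the case of a cycle. Discard graphs that still have more than $2h$ edges, and subdivide every edge twice. The resulting simple graphs have $\cO(h)$ vertices. Babai and Luks \cite{BL} compute a canonical labeling of an $N$-vertex graph in time $\exp(N^{1/2+o(1)})$. Sorting the canonical forms, we complete the search in time $(4^h+6^h)2^{o(h)}n^{\cO(1)}\le8^hn^{\cO(1)}$.

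\emph{The embedding.} Fix a node $o_K$ in each core. Adjacent nodes are at distance at most $9c$ in $G$. So $G$ has a connected subgraph with $\cO(chqL)$ vertices that contains all nodes of $K^{++}$. Consider a level of the layout of $K$. Each component of its witness that meets the level is within distance $4c$ of this subgraph. Therefore the level lies on a nontrivial closed walk from $o_K$ of length at most
\[
\Delta=\cO(hk'+chqL)=\cO(ch^2L^{14}).
\]
We may also assume that $d_G(o_K,o_{K'})\le\Delta$ whenever a gate joins $K$ and $K'$.

We now assign lengths to $H^*$ and define a $1$-Lipschitz map $\omega$ from $H^*$ to $G$, both regarded as continuous spaces. Along $a_Kb_K$, the map follows the closed walks of the levels $0,1,\dots,s$ in this order, at unit speed. Along the edge of a gate, it follows a shortest path from $o_K$ to $o_{K'}$ at unit speed. Map each $v\in V$ to a point $f^*(v)$ at which the walk of its level visits $v$.

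Since $\omega(f^*(v))=v$, the map $f^*$ is non-contracting. An edge inside a cell joins equal or consecutive levels, so it is stretched to at most $2\Delta$. The ends of a cut edge lie in the levels next to the two ends of the edge of its gate, so it is stretched to at most $3\Delta$. Lemma~\ref{lem:catalogue} turns $f^*$ into a $(3\Delta+1)$-embedding into a host. Scaling by $2h$ makes the target an unweighted subdivision of $H$ of polynomial size.
\end{proof}

Carpenter \etal~\cite{CFLSS} also give an exact algorithm. In time $F(H,c)\,n^{\cO(1)}$, for some function $F$, it finds a $c$-embedding into a subdivision of $H$ whenever one exists. As they observe, it can be used when $c$ is small compared with $h$. The following corollary is the only place where we rely on it.

\begin{corollary}\label{cor:noH}
In time $F'(H)\,n^{\cO(1)}$, for some function $F'$, the distortion in Theorem~\ref{thm:main} can be replaced by $\cO(c\log^{15}(2c))$, with a constant independent of $H$.
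\end{corollary}
\begin{proof}
If $h^2\le\log(2c)$, use Theorem~\ref{thm:main}. Otherwise $c<2^{h^2}$, and we use the exact algorithm.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The \emph{bandwidth} of a graph is the minimum, over all orderings of its vertices, of the largest difference in position between the ends of an edge. We use two known results.
\begin{itemize}
\item Approximating the bandwidth of an $N$-vertex tree within any constant is NP-hard. For a sufficiently small constant $\varepsilon>0$, a polynomial-time algorithm with ratio $\varepsilon\sqrt{\log N/\log\log N}$ would give quasi-polynomial time algorithms for all of NP \cite{DFU}.
\item Unless the Exponential Time Hypothesis (ETH) fails, Hamiltonicity of a graph $J$ cannot be decided in time $2^{o(|V(J)|+|E(J)|)}$ \cite[Chapter~14]{book}.
\end{itemize}

\begin{theorem}\label{thm:lower}
\textup{(a)} For every fixed $H$, it is NP-hard to approximate the minimum distortion within any constant, even when $G$ is a tree. A polynomial-time algorithm with ratio $o(\sqrt{\log n/\log\log n})$ would give quasi-polynomial time algorithms for all of NP.
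\textup{(b)} Unless ETH fails, the task in Theorem~\ref{thm:main} cannot be solved in time $2^{o(h)}n^{\cO(1)}$, even if distortion $(ch)^{\cO(1)}$ is allowed.
\end{theorem}
\begin{proof}
(a) Let $J$ be a tree with $N\ge2$ vertices and bandwidth $b$. Obtain $G$ by attaching $N$ new leaves to every vertex of $J$. Walk through the vertices of $J$ in an optimal order, visiting the new leaves of each vertex before moving on. Each vertex takes at most $3N$ steps. The times of these visits give a $3Nb$-embedding of $G$ into the line, and hence into a host.

Conversely, take a $c'$-embedding of $G$ into a host, with $c'$ an integer, and apply Lemma~\ref{lem:opt}. If a level contains $s$ vertices of $J$, then their $sN$ new leaves lie in three levels, so $s\le18hc'/N$. Ordering $J$ by levels gives bandwidth at most $36hc'/N$. Thus a ratio $\alpha$ for distortion gives a ratio $\cO(h\alpha)$ for bandwidth, and $n=N^2+N$.

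(b) Let $J$ be a connected graph with $N\ge3$ vertices. Obtain $H$ by adding a vertex adjacent to all of $J$. Then $J$ is Hamiltonian if and only if $H$ contains the wheel with $N$ spokes as a subgraph. Indeed, if the added vertex lies on the rim, it can be exchanged with the hub.

Let $c'=h^{\cO(1)}$ be an integer bound on the distortion guaranteed for $c=1$. Obtain $G$ from the wheel by replacing each edge with a path of length $6c'$. If $J$ is Hamiltonian, then $G$ has a $1$-embedding: give the edges of the wheel length $6c'$ and all other edges of $H$ length $n$.

Conversely, suppose that $G$ has a $c'$-embedding into a host $X$. For each vertex $v$ of the wheel let $X_v=X[\ball_G(v,2c')]$. For each edge $uv$ of the wheel, take a minimal path from $X_u$ to $X_v$ within the image of the subdivided edge. Its interior lies in the image of the middle third of that edge. By \eqref{eq:fat}, applied with $c'$, these sets and paths exhibit the wheel as a minor of a subdivision of $H$. The wheel is simple and has minimum degree three, so it is a minor of $H$. It has as many vertices as $H$, so it is a subgraph of $H$.

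The algorithm therefore decides whether $J$ is Hamiltonian. Since $h=N+|E(J)|$ and $n=h^{\cO(1)}$, the claim follows.
\end{proof}

\end{document}
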